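# A Dolbeault realization of holonomic D-modules and the local structure of cohomology jump loci

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yun proved that, for a complex of mixed Hodge modules on an abelian variety, the nonabelian Hodge correspondence identifies the de Rham and Dolbeault cohomology jump loci as sets. We remove the Hodge hypothesis, and we replace the equality of sets by a local isomorphism of Fourier–Mukai transforms. To do so we construct an exact functor from all holonomic D-modules on a smooth projective variety to coherent sheaves on its cotangent bundle. It extends both Saito's $\operatorname{gr}^F$ and the Corlette–Simpson correspondence, and it commutes with direct images. We also compare the jump schemes in every rank on every smooth projective variety.

## 1. Introduction

### 1.1. Notation

We work over $\mathbb C$, and varieties are connected. Let $\operatorname{Hol}(X)$ be the category of algebraic holonomic $\mathscr D_X$-modules, regular or not. By Beilinson [Be], $D^b_h(X)=D^b\operatorname{Hol}(X)$. A Higgs sheaf is a quasi-coherent sheaf on $T^*X$, viewed as a $\operatorname{Sym}T_X$-module. We write $R\Gamma_{\rm dR}$ and $R\Gamma_{\rm Dol}$ for the hypercohomology of the de Rham and Dolbeault complexes, placed in degrees $-\dim X,\dots,0$. For a proper map $f:X\to Y$, the direct image of a Higgs sheaf is
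$$f_\diamond G=Rf_*\big(\omega_{X/Y}\otimes G\otimes^L_{\operatorname{Sym}T_X}f^*\operatorname{Sym}T_Y\big).$$

Let $K$ be a perfect complex on a scheme, locally represented by a bounded free complex $(K^\bullet,d)$. Its *jump scheme* $S^k_m(K)$ is defined by the minors of $d^{k-1}\oplus d^k$ of size $\operatorname{rk}K^k-m+1$ [BW]. Its points are those where the derived fibre has $\dim H^k\ge m$.

For an abelian variety $A$, let $A^\natural$ and $A_{\rm Dol}=\hat A\times H^0(A,\Omega^1_A)$ be the groups of flat line bundles and of topologically trivial Higgs line bundles. The nonabelian Hodge correspondence is a non-holomorphic group isomorphism $\operatorname{NAH}:A^\natural\to A_{\rm Dol}$. The Fourier–Mukai transforms $\operatorname{FM}(M)$ on $A^\natural$ and $\operatorname{FM}^D(G)$ on $A_{\rm Dol}$ are the relative de Rham and Dolbeault cohomologies of $M$ and $G$ twisted by the universal line bundles.

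### 1.2. Previous results

Extending work of Green–Lazarsfeld, Arapura and Simpson, Schnell [Sch] proved that the jump loci of $\operatorname{FM}(M)$ are *linear* for every $M\in D^b_h(A)$. This means that they are finite unions of translates of subgroups pulled back from quotients of $A$. On the Dolbeault side, Popa–Schnell [PS] treated Hodge modules of geometric origin. The result we improve is the following.

**Theorem (Yun [Y, Theorem 1.6]).** *For $M\in D^b\operatorname{MHM}(A)$, the map $\operatorname{NAH}$ sends the set $S^k_m(\operatorname{FM}(M))$ onto the set $S^k_m(\operatorname{FM}^D(\operatorname{gr}^FM))$, which is linear.*

The other closest results are these.

* Simpson [Si1, Si2] proved that flat bundles are equivalent to semistable Higgs bundles with vanishing Chern classes. He compared their cohomology and proved that their moduli spaces are isosingular. Tran [Tr1], building on [BBT], recently extended the equivalence to logarithmic connections with nilpotent residues on curves.
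* The theory of Sabbah and Mochizuki [Sa, M1, M2] attaches a Higgs sheaf to a holonomic module *equipped with a mixed twistor structure*, for instance a semisimple one. Their strictness theorem gives equality of de Rham and Dolbeault dimensions for such modules and their twists by semisimple flat bundles.
* Budur–Wang [BW] described germs of jump schemes at semisimple points, with coefficients in a semisimple local system. Bhatt–Schnell–Scholze [BSS] described the completed stalks of the transform of a simple perverse sheaf of geometric origin. Lefèvre [L] and Tran [Tr2] put mixed Hodge structures on jump ideals of local systems.

### 1.3. New results

A general holonomic module has no Hodge or twistor structure, and no good filtration can make Yun's theorem true for it. Indeed, the loci of any $\operatorname{gr}^FM$ are invariant under scaling the Higgs field, which already fails to match when $M$ is a non-unitary flat line bundle. We construct the object that replaces $\operatorname{gr}^FM$.

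**Theorem A.** *For every smooth projective variety $X$ there is a canonical faithful exact functor*
$$\Sigma:\operatorname{Hol}(X)\longrightarrow\operatorname{Coh}(T^*X).$$
*Extended termwise to $D^b_h(X)$, it has the following properties, with natural isomorphisms.*

1. *$\Sigma M\cong\operatorname{gr}^FM$ for $M\in D^b\operatorname{MHM}(X)$, the grading being forgotten.*
2. *$\Sigma(V\otimes M)\cong\Sigma V\otimes_{\mathcal O_X}\Sigma M$ for every flat bundle $V$.*
3. *$\Sigma f_+\cong f_\diamond\Sigma$ for every morphism $f$ of smooth projective varieties. In particular $R\Gamma_{\rm dR}(M)\cong R\Gamma_{\rm Dol}(\Sigma M)$.*
4. *$\Sigma$ restricts to an equivalence from flat bundles to semistable Higgs bundles with vanishing rational Chern classes. On semisimple flat bundles it is the Corlette–Simpson correspondence.*

The Lie algebra of $A^\natural$ is $H^1(A,\mathbb C)$. The Hodge decomposition identifies it with the Lie algebra $H^{0,1}\oplus H^{1,0}$ of $A_{\rm Dol}$. For a point $z$ of either group, put $e_z(v)=z\cdot\exp v$ for $v\in H^1(A,\mathbb C)$.

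**Theorem B.** *Let $M\in D^b_h(A)$ be arbitrary. Let $x\in A^\natural$ and $y=\operatorname{NAH}(x)$.*

1. *On an analytic neighbourhood of $0\in H^1(A,\mathbb C)$ there is an isomorphism in the derived category*
$$e_x^*\operatorname{FM}(M)\cong e_y^*\operatorname{FM}^D(\Sigma M).$$
*In particular, the de Rham and Dolbeault jump schemes have equal germs in these coordinates, and the two transforms have isomorphic cohomology sheaves there.*
2. *$\operatorname{NAH}$ maps the set $S^k_m(\operatorname{FM}(M))$ onto the set $S^k_m(\operatorname{FM}^D(\Sigma M))$. The latter is linear. If $M$ is a single module and $m\ge1$, it has codimension at least $2|k|$.*
3. *If $M\in D^b\operatorname{MHM}(A)$, so that $\Sigma M=\operatorname{gr}^FM$, then the common germs of the jump schemes are defined by homogeneous polynomials on $H^1(A,\mathbb C)$.*

Yun's theorem is the Hodge case of (2). Parts (1) and (3) strengthen it even in that case.

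For higher rank, fix $x_0\in X$ and $r\geq 1$. Let $\mathbf R_{\rm dR}$ and $\mathbf R_{\rm Dol}$ be Simpson's fine moduli schemes [Si2] of the rank $r$ objects in Theorem A(4), framed at $x_0$. Twisting by the universal bundles and taking relative cohomology gives perfect complexes $K_{\rm dR}(M)$ and $K_{\rm Dol}(G)$ on them.

**Theorem C.** *The functor $\Sigma$ induces a bijection $x\mapsto y$ from $\mathbf R_{\rm dR}(\mathbb C)$ to $\mathbf R_{\rm Dol}(\mathbb C)$, and isomorphisms $\widehat{\mathcal O}_x\cong\widehat{\mathcal O}_y$. Under them,*
$$K_{\rm dR}(M)\otimes\widehat{\mathcal O}_x\cong K_{\rm Dol}(\Sigma M)\otimes\widehat{\mathcal O}_y$$
*for every $M\in D^b_h(X)$ and every $x$, semisimple or not. Hence the formal germs of all the jump schemes correspond, simultaneously for all $M$.*

The proof shows that holonomic modules are obtained from mixed twistor modules by extending scalars along the functor "fibre at $\lambda=1$" on mixed twistor structures. That functor is isomorphic to the fibre at $\lambda=0$, so restriction to $\lambda=0$ descends to $\operatorname{Hol}(X)$. The idea of recovering ordinary sheaves by such an extension of scalars comes from work of Ayoub and Tubach on motivic sheaves; see also [JT]. There it reaches the sheaves of geometric origin. Here Mochizuki's theorem on simple modules lets it reach all holonomic modules.

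## 2. The input from twistor theory

A *mixed twistor structure* is a vector bundle $H$ on $\mathbb P^1$ with a finite filtration $W$ by subbundles such that $\operatorname{gr}^W_kH$ is a sum of copies of $\mathcal O(k)$. These form a rigid abelian tensor category $\operatorname{MTS}$, and each fibre $H\mapsto H_\lambda$ is a faithful exact tensor functor [Si3].

For $X$ smooth and quasi-projective, let $\mathcal T(X)$ be the category of algebraic, graded polarizable, possibly wild mixed twistor D-modules that are purely imaginary, meaning that their KMS spectrum lies in $\mathbb R\times\sqrt{-1}\,\mathbb R$. An object $\mathcal M$ has an underlying module $\mathcal M''$ over $\mathscr R_X=\mathcal O_{X\times\mathbb C_\lambda}\langle\lambda T_X\rangle$. We use the following known results.

**(T1)** [M2, Chapters 7, 14]. The category $\mathcal T(X)$ is $\mathbb C$-linear abelian, and $\mathcal T({\rm pt})=\operatorname{MTS}$. The functor $\mathcal M\mapsto\mathcal M''$ is exact, and $\mathcal M''$ is good and flat over $\mathbb C_\lambda$. Restriction to $\lambda=1$ gives a faithful exact functor $\Xi:\mathcal T(X)\to\operatorname{Hol}(X)$. For projective $X$, restriction to $\lambda=0$ and GAGA give an exact functor $\Xi_0:\mathcal T(X)\to\operatorname{Coh}(T^*X)$.

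**(T2)** [M2, Chapters 9–11]. The smooth objects, that is, the admissible variations of mixed twistor structure, form a Serre subcategory $\mathcal T^{\rm sm}(X)$. Their $\mathscr R$-modules are vector bundles with $\lambda$-connection, and their fibres at points of $X$ lie in $\operatorname{MTS}$. They form a rigid tensor category that acts on $\mathcal T(X)$ by exact functors, through $\otimes_{\mathcal O}$ on $\mathscr R$-modules. In particular $\operatorname{MTS}$ acts through constant variations. Over a dense open subset of its support, every object is the direct image of a smooth object.

**(T3)** [M2, Chapter 14]. On $D^b\mathcal T$ there are adjoint pairs $(f^*,f_*)$ and $(f_!,f^!)$ commuting with the action of $\operatorname{MTS}$. The functor $\Xi$ carries them, with their adjunctions, to the usual ones on $D^b_h$. For $a:X\to{\rm pt}$, the object $a^*H[\dim X]$ is the constant variation with fibre $H$. We suppress a constant rank one twist that depends on weight conventions.

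**(T4)** [Sa; M1, Chapter 18; M2, Chapter 7]. For a morphism $f$ of smooth projective varieties, $(\mathcal H^if_*\mathcal M)''$ is the $i$-th direct image of $\mathcal M''$. These direct images are therefore flat over $\mathbb C_\lambda$, and so
$$\Xi\,\mathcal H^if_*\mathcal M\cong\mathcal H^if_+\Xi\mathcal M,\qquad \Xi_0\mathcal H^if_*\mathcal M\cong\mathcal H^if_\diamond\Xi_0\mathcal M .$$

**(T5)** [M1, Theorem 19.4.1]. For projective $X$, every simple holonomic module is $\Xi\mathcal S$ for a pure object $\mathcal S\in\mathcal T(X)$. For a simple flat bundle, $\mathcal S$ is the smooth object given by the harmonic metric, and $\Xi_0\mathcal S$ is the corresponding stable Higgs bundle [Si1, Si3].

**(T6)** [M2, §13.5]. There is an exact functor $\operatorname{MHM}(X)\to\mathcal T(X)$ for which $\mathcal M''$ is the analytified Rees module of the Hodge filtration. On variations it is Simpson's Rees construction [Si3].

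For the tame case of this formalism see also [BBT]. That case suffices if one wants our theorems only for regular holonomic modules.

The next lemma is a form of Deligne's splitting; compare [BBT, Lemma 4.15] and [Tr1, Lemma 2.7].

**Lemma 2.1.** *(a) There is a canonical isomorphism of tensor functors $s_H:H_1\to H_0$ on $\operatorname{MTS}$. For a pure Hodge structure it is the isomorphism $H_{\mathbb C}\to\operatorname{gr}_FH_{\mathbb C}$ given by the Hodge decomposition.*

*(b) For each $t\in\mathbb C^*$, the functor $H\mapsto H_1$ has a tensor automorphism $g_t$ that equals $t^k$ on pure objects of weight $k$.*

*Proof.* Put $H^\flat=\sum_k(W_kH)(-k\cdot\infty)\subset H(*\infty)$. If $H=\bigoplus H^{(k)}$ is any splitting of $W$ near $\infty$, then $H^\flat=\bigoplus H^{(k)}(-k\cdot\infty)$ there. Hence $H\mapsto H^\flat$ is a tensor functor. Also $H^\flat$ is an iterated extension of the trivial bundles $(\operatorname{gr}^W_kH)(-k\cdot\infty)$, so it is trivial. Evaluation of global sections thus identifies all its fibres. Since $H^\flat=H$ over $\mathbb A^1$, this defines $s_H$.

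For a pure Hodge structure, the global sections of $H^\flat$ are spanned by the $\lambda^{-p}v$ with $v\in H^{p,q}$. This proves (a).

The local splitting also shows that $H^\flat_\infty$ is the direct sum of the images of the sheaves $(W_kH)(-k\cdot\infty)$. This grading is functorial and compatible with tensor products. Transporting it to $H_1$ proves (b). ∎

## 3. Morphisms between the underlying D-modules

Consider pairs $(H,h)$ with $H\in\operatorname{MTS}$ and $h\in H_1$, and morphisms that preserve the marked vectors. This category has finite products and equalizers, so it is cofiltered.

**Proposition 3.1.** *For $\mathcal M,\mathcal N\in D^b\mathcal T(X)$, the map*
$$\varinjlim_{(H,h)}\operatorname{Hom}(H\otimes\mathcal M,\mathcal N)\longrightarrow\operatorname{Hom}_{D^b_h(X)}(\Xi\mathcal M,\Xi\mathcal N),\qquad \Phi\longmapsto\Xi(\Phi)\circ(h\otimes-),$$
*is bijective.*

*Proof.* The colimit is filtered, so the map is a morphism of cohomological functors in each variable. We may therefore use the five lemma in either variable.

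*Step 1: $X$ is a point and $\mathcal M$ is the unit.* We may assume $\mathcal N=H'[i]$ with $H'\in\operatorname{MTS}$. For $i<0$ both sides vanish.

For $i=0$ the map sends $\Phi:H\to H'$ to $\Phi(h)\in H'_1$. It is surjective, as we see by taking $\Phi={\rm id}$. If $\Phi(h)=0$, then $\Phi$ becomes zero on the pair $(\ker\Phi,h)$. So the map is injective.

For $i>0$, each class in $\operatorname{Ext}^i(H,H')$ is killed by an epimorphism $\tilde H\to H$, and $h$ lifts to $\tilde H_1$. So both sides vanish.

*Step 2: $\mathcal M=j_!\mathcal V$*, where $j:U\to X$ is a smooth locally closed subvariety and $\mathcal V\in\mathcal T^{\rm sm}(U)$. Let $a:U\to{\rm pt}$ and put $\mathcal K=a_*(\mathcal V^\vee\otimes j^!\mathcal N)[-\dim U]$. By (T2) and (T3), naturally in $H$,
$$\operatorname{Hom}(H\otimes j_!\mathcal V,\mathcal N)=\operatorname{Hom}(H\otimes\mathcal V,j^!\mathcal N)=\operatorname{Hom}(H,\mathcal K).$$
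The functor $\Xi$ carries this identification to the analogous one,
$$\operatorname{Hom}(H_1\otimes\Xi\mathcal M,\Xi\mathcal N)=\operatorname{Hom}(H_1,\Xi\mathcal K),$$
which is natural in the vector space $H_1$. So the assertion follows from Step 1 applied to $\mathcal K$.

*Step 3: the objects of Step 2 generate $D^b\mathcal T(X)$.* Let $0\ne\mathcal M\in\mathcal T(X)$ have support $Z$. By (T2) there is a nonempty smooth open $U\subset Z$, with inclusion $j:U\to X$, such that $\mathcal V=j^!\mathcal M$ is a smooth object. The cone of $j_!\mathcal V\to\mathcal M$ is supported in $Z\setminus U$. Noetherian induction finishes the proof. ∎

## 4. Extending functors to all holonomic modules

Let $X$ be projective. In this section $(\mathcal T,\mathcal A)$ denotes either $(\mathcal T(X),\operatorname{Hol}(X))$ or $(\mathcal T^{\rm sm}(X),\operatorname{Flat}(X))$, where $\operatorname{Flat}(X)$ is the category of flat bundles. In both cases:

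* all objects have finite length, by (T1);
* every simple object of $\mathcal A$ is in the image of $\Xi$, by (T5);
* Proposition 3.1 holds for $\operatorname{Hom}$ and $\operatorname{Ext}^1$, since these groups do not change on passing to a Serre subcategory.

The categories $\operatorname{Ind}\mathcal T$ and $\operatorname{Ind}\mathcal A$ are Grothendieck categories in which every object is the union of its finite length subobjects.

Let $\mathcal B$ be a $\mathbb C$-linear Grothendieck category. All functors are $\mathbb C$-linear. We extend them to ind-objects by filtered colimits, which preserves exactness.

A *balanced functor* is a functor $F:\mathcal T\to\mathcal B$ with isomorphisms $H_1\otimes F\mathcal M\cong F(H\otimes\mathcal M)$ that are natural in $H$ and $\mathcal M$, unital and associative. For $h\in H_1$ we write $b_h:F\mathcal M\to F(H\otimes\mathcal M)$ for the resulting map. Thus $b_{h'}b_h=b_{h'\otimes h}$. A natural transformation is *balanced* if it commutes with all the $b_h$. For any functor $E:\mathcal A\to\mathcal B$, the composite $E\Xi$ is balanced, with $b_h=E(h\otimes-)$.

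Call an object of $\operatorname{Ind}\mathcal A$ *standard* if it is given as $\Xi I$ with $I$ injective in $\operatorname{Ind}\mathcal T$.

**Theorem 4.1.** *Let $E,E':\mathcal A\to\mathcal B$ be functors and $\eta:E\Xi\to E'\Xi$ a balanced transformation.*

*(a) $\eta$ commutes with all $\mathscr D$-linear maps $\Xi\mathcal M\to\Xi\mathcal N$, for $\mathcal M,\mathcal N\in\operatorname{Ind}\mathcal T$.*

*(b) Standard objects are injective, and every object of $\operatorname{Ind}\mathcal A$ embeds in one.*

*(c) If $E$ and $E'$ are exact, then $\eta$ extends uniquely to a transformation $E\to E'$. The extension is an isomorphism if $\eta$ is.*

*(d) Every exact balanced functor $F:\mathcal T\to\mathcal B$ is isomorphic, as a balanced functor, to $\bar F\Xi$ for an exact functor $\bar F:\mathcal A\to\mathcal B$.*

*Proof.* (a) For objects of $\mathcal T$, every such map has the form $\Xi(\Phi)\circ(h\otimes-)$ by Proposition 3.1, and $\eta$ commutes with both factors. For ind-objects, use
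$$\operatorname{Hom}(\Xi\varinjlim\mathcal M_\alpha,\ \Xi\varinjlim\mathcal N_\beta)=\varprojlim_\alpha\varinjlim_\beta\operatorname{Hom}(\Xi\mathcal M_\alpha,\Xi\mathcal N_\beta).\tag{4.1}$$

(b) Let $I$ be injective, let $S=\Xi\mathcal S$ be simple, and let $e\in\operatorname{Ext}^1(S,\Xi I)$. Some finite length subobject of the middle term of $e$ surjects onto $S$. Hence $e$ comes from a class $e'\in\operatorname{Ext}^1(S,\Xi\mathcal N)$ with $\mathcal N\subset I$ of finite length.

By Proposition 3.1, $e'=\Xi(\epsilon)\circ(h\otimes-)$ for some $\epsilon\in\operatorname{Ext}^1(H\otimes\mathcal S,\mathcal N)$. The pushout of $\epsilon$ to $I$ splits, so $e=0$.

A proper essential extension of $\Xi I$ would contain a nonsplit extension of a simple object by $\Xi I$. So there is none, and $\Xi I$ is injective.

Now let $M\in\operatorname{Ind}\mathcal A$. Its socle has the form $\Xi(\bigoplus\mathcal S_\alpha)$. Embed $\bigoplus\mathcal S_\alpha$ in an injective $I$, and extend the resulting map on the socle to $M\to\Xi I$. This map is injective because the socle is essential.

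(c) Choose an exact sequence $0\to M\to J^0\to J^1$ with $J^0,J^1$ standard. By (a), $\eta$ induces a map $EM\to E'M$. Morphisms lift to such sequences by (b). So (a) shows that this map is natural, is independent of choices, and extends $\eta$. It is unique because $E'M\to E'J^0$ is injective. If $\eta$ is invertible, its inverse extends as well.

(d) We first define $F$ on $\mathscr D$-linear maps. For $\phi=\Xi(\Phi)\circ(h\otimes-):\Xi\mathcal M\to\Xi\mathcal N$, put
$$F\phi=F(\Phi)\circ b_h .$$
By naturality in $H$, this formula respects the transition maps in Proposition 3.1. So $F\phi$ is well defined and linear in $\phi$. Taking for $H$ the unit shows that it agrees with $F$ on morphisms of $\mathcal T$.

If $\psi$ is represented by $(H',h',\Psi)$, then $\psi\phi$ is represented by $(H'\otimes H,\ h'\otimes h,\ \Psi\circ(H'\otimes\Phi))$. Therefore
$$F(\psi\phi)=F(\Psi)\,F(H'\otimes\Phi)\,b_{h'}b_h=F(\Psi)\,b_{h'}\,F(\Phi)\,b_h=F\psi\circ F\phi .$$
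By (4.1), this additive functor extends to $\mathscr D$-linear maps between images of ind-objects.

For $M\in\mathcal A$, choose a resolution $M\to\Xi I^\bullet$ by standard objects. Its differentials are only $\mathscr D$-linear, but we can now apply $F$ to them. Put $F^iM=H^i(FI^\bullet)$. Injective resolutions are unique up to homotopy, and the horseshoe lemma applies. So the $F^i$ form a $\delta$-functor.

If $M=\Xi\mathcal M$, we may use $\Xi$ of an injective resolution of $\mathcal M$. Since $F$ is exact, we get $F^0M=F\mathcal M$ and $F^iM=0$ for $i>0$. Every simple object is of this form. By induction on length, $F^i=0$ on all of $\mathcal A$ for $i>0$. Hence $\bar F=F^0$ is exact.

The identification $\bar F\Xi\cong F$ is obtained by applying $F$ to the augmentations, so it is natural for $\mathscr D$-linear maps. Since $F(h\otimes-)=b_h$, it is balanced. ∎

## 5. Proof of Theorem A

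We have $\Xi_0(H\otimes\mathcal M)=H_0\otimes\Xi_0\mathcal M$. By Lemma 2.1, the maps $b_h=s_H(h)\otimes-$ make $\Xi_0$ a balanced functor to $\operatorname{QCoh}(T^*X)$.

**Definition.** $\Sigma$ is the exact functor on $\operatorname{Hol}(X)$ equipped with a balanced isomorphism $\Sigma\Xi\cong\Xi_0$.

By Theorem 4.1 it exists and is unique up to unique isomorphism. On a simple module $\Xi\mathcal S$ its value $\Xi_0\mathcal S$ is coherent, and it is nonzero by the last sentence of (T2). So $\Sigma$ takes coherent values and is faithful. On a point, $\Sigma$ is the identity, since it is linear and sends $\mathbb C$ to $\mathbb C$.

### Property (1)

Apply the isomorphism $\Sigma\Xi\cong\Xi_0$ and (T6) termwise to a bounded complex of mixed Hodge modules.

### Property (2)

Let $\operatorname{Higgs}^0(X)$ be the category of iterated extensions of stable Higgs bundles with vanishing rational Chern classes. By [Si1, Theorem 2], this is the category of Higgs bundles in A(4). By (T5) and exactness, $\Sigma$ sends $\operatorname{Flat}(X)$ into it. In particular $\Sigma V$ is locally free, so both sides of (2) are exact in each variable.

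The isomorphism $\Xi_0(\mathcal V\otimes\mathcal M)\cong\Xi_0\mathcal V\otimes\Xi_0\mathcal M$ of (T2) is balanced in each variable. For fixed $\mathcal V$, it extends to all $M$ by Theorem 4.1(c). By uniqueness, the extension is still natural and balanced in $\mathcal V$. So it extends to all flat bundles $V$, naturally in both variables. This proves (2).

Uniqueness also shows that these isomorphisms are associative, commutative and unital on $\operatorname{Flat}(X)$. Thus $\Sigma$ is a tensor functor there, and it commutes with duals.

### Property (3)

We factor $f$ through its graph, so it suffices to treat closed embeddings and projections. For every $i$, (T4) gives an isomorphism
$$\Sigma\,\mathcal H^if_+(\Xi\mathcal M)\cong\Xi_0\mathcal H^if_*\mathcal M\cong\mathcal H^if_\diamond\Sigma(\Xi\mathcal M).\tag{5.1}$$
It is balanced, because the isomorphisms in (T4) commute with $H\otimes-$. Both sides commute with filtered colimits. So (5.1) holds for ind-objects, and it is natural for $\mathscr D$-linear maps by Theorem 4.1(a).

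For a closed embedding, $f_+$ and $f_\diamond$ are exact, and Theorem 4.1(c) gives the result. Now let $p:Z\times Y\to Y$ be a projection, with $d=\dim Z$.

**Lemma 5.1.** *If $J$ is injective in $\operatorname{Ind}\operatorname{Hol}(Z\times Y)$, then $\mathcal H^ip_+J=0$ for $i\ne-d$.*

*Proof.* The functor $P=p_+[-d]$ sends modules to complexes in degrees $\ge0$. It is right adjoint to the exact functor $q=\mathcal O_Z\boxtimes-$.

Let $N\subset J$ be holonomic. By [Be], we can represent $PN$ by a bounded complex $K^\bullet$ of holonomic modules in degrees $\ge0$. Likewise we can represent the counit by maps of complexes $qK^\bullet\to N^\bullet\leftarrow N$, where $N^\bullet$ is a bounded holonomic resolution of $N$ in degrees $\ge0$.

The composite $qK^\bullet\to N^\bullet\to N^0$ factors through $qK^0$. By adjunction, $PN\to PN^0$ factors through $K^0$, so it is zero on $\mathcal H^i$ for $i>0$. Since $J$ is injective, $N\to J$ factors through the monomorphism $N\to N^0$. Taking the colimit over $N$ gives $\mathcal H^iPJ=0$ for $i>0$. ∎

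By (5.1), a standard object $J$ also satisfies $\mathcal H^ip_\diamond\Sigma J=0$ for $i\ne-d$.

Fix a finite affine cover of $Z$. The associated Čech complexes of the relative de Rham and Dolbeault complexes compute $p_+$ and $p_\diamond$. They are bounded complexes of exact functors, in degrees $\ge-d$.

Given a bounded holonomic complex $N$, choose a quasi-isomorphism $N\to J^\bullet$ to a bounded below complex of standard objects. By the two vanishing statements, the inclusions of the kernels in degree $-d$ induce
$$(\mathcal H^{-d}p_+)(J^\bullet)[d]\simeq p_+N,\qquad (\mathcal H^{-d}p_\diamond)(\Sigma J^\bullet)[d]\simeq p_\diamond\Sigma N,\tag{5.2}$$
where the functors on the left are applied termwise.

The first left side is a complex of ind-holonomic modules with bounded holonomic cohomology. By [Be], it represents $p_+N$ in $D^b\operatorname{Hol}(Y)$. By (5.1), $\Sigma$ carries it to the second left side. The resolution is functorial up to homotopy, so (3) follows.

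We shall need this comparison with coefficients.

**Lemma 5.2.** *Let $R$ be a finite-dimensional commutative $\mathbb C$-algebra acting on a flat bundle $V$, and let $M\in D^b_h(X)$. Then*
$$R\Gamma_{\rm dR}(V\otimes M)\cong R\Gamma_{\rm Dol}(\Sigma V\otimes\Sigma M)\quad\text{in }D(R).$$

*Proof.* Represent $M$ by a bounded holonomic complex and put $N=V\otimes M$. If an ind-holonomic module with an $R$-action embeds in $\Xi I$, then it embeds $R$-linearly in $\operatorname{Hom}_{\mathbb C}(R,\Xi I)$. This object is again standard. So we can choose $N\to J^\bullet$ to be an $R$-linear resolution.

Take $Y={\rm pt}$ above. The maps (5.2) are $R$-linear, being functorial at the level of complexes. The isomorphism (5.1) is $R$-linear because it is natural for $\mathscr D$-linear maps. The same holds for the isomorphism in (2). ∎

### Property (4)

Let $n=\dim X$, and let $V,V'$ be flat bundles. By (2) and (3), the spaces
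$$\operatorname{Ext}^i(V,V')=H^{i-n}_{\rm dR}(V^\vee\otimes V')\quad\text{and}\quad\operatorname{Ext}^i(\Sigma V,\Sigma V')=H^{i-n}_{\rm Dol}\big((\Sigma V)^\vee\otimes\Sigma V'\big)$$
have the same finite dimension. Being faithful, $\Sigma$ is therefore fully faithful on $\operatorname{Flat}(X)$. It is then injective on $\operatorname{Ext}^1$, hence bijective on $\operatorname{Ext}^1$. So its essential image is closed under extensions.

By (T5), $\Sigma$ is the Corlette–Simpson correspondence on semisimple objects. Its image thus contains all stable objects of $\operatorname{Higgs}^0(X)$ [Si1], and so it is all of $\operatorname{Higgs}^0(X)$. This completes the proof of Theorem A. ∎

## 6. Proof of Theorem C

We first check that $K_{\rm dR}$ and $K_{\rm Dol}$ are perfect and commute with derived base change. Let $\mathcal E$ be a family of flat or Higgs bundles over an affine scheme of finite type. The Čech complex computing the relative cohomology of $\mathcal E\otimes M$ is bounded, is flat over the base, and commutes with base change.

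Its cohomology is coherent. To see this, resolve $M$ on the left by modules $\Lambda\otimes_{\mathcal O}Q$, where $Q$ is a vector bundle and $\Lambda$ is $\mathscr D_X$ or $\operatorname{Sym}T_X$. For such a module, the de Rham or Dolbeault complex is quasi-isomorphic to $\omega_X\otimes Q\otimes\mathcal E$. Perfectness follows.

**Lemma 6.1.** *Let $(O,\mathfrak m)$ be a noetherian local ring and $K,K'$ perfect complexes over it. If $K\otimes^LO/\mathfrak m^j\cong K'\otimes^LO/\mathfrak m^j$ in $D(O/\mathfrak m^j)$ for every $j$, then $K\cong K'$.*

*Proof.* Take $K$ and $K'$ to be minimal free complexes. The chain maps $K\to K'$ form the kernel of a linear map $\delta:P\to Q$ of finite free modules, where $P$ is the module of all degree zero maps. By Artin–Rees, $\delta(P)\cap\mathfrak m^jQ\subset\delta(\mathfrak mP)$ for some $j\geq 1$.

The given isomorphism modulo $\mathfrak m^j$ is represented by a chain map, which is invertible by minimality. Lift it to $u\in P$. Then $\delta u\in\mathfrak m^jQ$, so $\delta u=\delta u'$ for some $u'\in\mathfrak mP$. The chain map $u-u'$ is invertible modulo $\mathfrak m$, hence invertible. ∎

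Next we treat framings. For $\mathcal V\in\mathcal T^{\rm sm}(X)$, apply Lemma 2.1 to the fibre of $\mathcal V$ at $x_0$. This gives an isomorphism $(\Xi\mathcal V)|_{x_0}\cong(\Xi_0\mathcal V)|_{x_0}$, which is balanced because $s$ respects tensor products. By Theorem 4.1(c) it extends to a natural isomorphism
$$V|_{x_0}\cong(\Sigma V)|_{x_0},\qquad V\in\operatorname{Flat}(X).\tag{6.1}$$

Let $(R,\mathfrak m)$ be a finite-dimensional local $\mathbb C$-algebra. An $R$-point of $\mathbf R_{\rm dR}$ is the same as an object $V$ of $\operatorname{Flat}(X)$ with an $R$-action and an $R$-linear isomorphism $V|_{x_0}\cong R^r$. The same holds for $\mathbf R_{\rm Dol}$ and $\operatorname{Higgs}^0(X)$.

Indeed, a family over $R$ is an iterated extension of its closed fibre, so it is such an object. Conversely, for such an object, $V/\mathfrak mV$ lies in the same category and is thus a vector bundle of rank $r$. By Nakayama's lemma, $V$ is locally a quotient of $(\mathcal O_X\otimes R)^r$. Comparing ranks over $\mathcal O_X$ shows that the quotient map is an isomorphism.

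Theorem A(4) and (6.1) now give bijections
$$\mathbf R_{\rm dR}(R)\xrightarrow{\ \sim\ }\mathbf R_{\rm Dol}(R).\tag{6.2}$$
They are functorial in $R$, because an exact linear functor commutes with $-\otimes_RR'$. Hence they induce a bijection $x\mapsto y$ on closed points and isomorphisms $\widehat{\mathcal O}_x\cong\widehat{\mathcal O}_y$.

Over $R=\widehat{\mathcal O}_x/\mathfrak m^j$, the functor $\Sigma$ carries the universal flat bundle to the universal Higgs bundle. By Lemma 5.2 and base change, the two complexes in Theorem C become isomorphic over every such $R$. Lemma 6.1 finishes the proof. ∎

## 7. Proof of Theorem B

Take $X=A$, $x_0=0$ and $r=1$. Then $\mathbf R_{\rm dR}=A^\natural$ and $\mathbf R_{\rm Dol}=A_{\rm Dol}$, and the two complexes are $\operatorname{FM}$ and $\operatorname{FM}^D$.

### Part (1)

By Theorem A(2) and exactness, $\Sigma$ preserves tensor products over $\mathcal O_A\otimes R$. So (6.2) is a group isomorphism. For $R=\mathbb C$ it is $\operatorname{NAH}$.

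In characteristic zero, a homomorphism of commutative formal groups is linear in exponential coordinates. Hence there is a linear isomorphism $\kappa:H^1(A,\mathbb C)\to H^{0,1}\oplus H^{1,0}$ such that (6.2) is
$$x\cdot\exp v\longmapsto\operatorname{NAH}(x)\cdot\exp\kappa(v),\qquad v\in H^1(A,\mathbb C)\otimes\mathfrak m_R.\tag{7.1}$$
Taking $R=\mathbb C[\epsilon]/\epsilon^2$ shows that $\kappa$ is the map induced by $\Sigma$ on $\operatorname{Ext}^1(\mathcal O_A,\mathcal O_A)$.

We claim that $\kappa$ is the Hodge decomposition. Let $H=H^1(A,\mathbb Q)^\vee$. Choose a basis $\omega_i$ of $H^{1,0}$, and let $u_i,u_i'$ be the basis of $H_{\mathbb C}$ dual to $\omega_i,\bar\omega_i$. Consider the standard variation of mixed Hodge structure
$$0\to H\otimes\mathcal O_A\to L\to\mathcal O_A\to0 .$$
It has a $C^\infty$ frame $e,u_i,u'_i$, in which the $u_i,u_i'$ are flat and
$$\nabla e=\sum_i(\omega_i\otimes u_i+\bar\omega_i\otimes u_i'),\qquad F^1=0,\quad F^0=\langle e,u_i'\rangle,\quad F^{-1}=L .$$
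In $\operatorname{gr}_FL=\Sigma L$ we therefore have $\bar\partial e=\sum\bar\omega_i\otimes u'_i$ and $\theta e=\sum\omega_i\otimes u_i$.

The flat extension with class $v\in H^1(A,\mathbb C)$ is the pushout of $L$ along $v:H_{\mathbb C}\to\mathbb C$. Since $\Sigma$ is exact and $\Sigma\Xi\cong\Xi_0$ is balanced, $\Sigma$ carries it to the pushout of $\operatorname{gr}_FL$ along $v\circ s_H^{-1}$. By Lemma 2.1, $s_H$ sends $u_i,u_i'$ to their classes in $\operatorname{gr}_F$. So this pushout has class $(v^{0,1},v^{1,0})$, which proves the claim.

By (7.1) and Lemma 5.2, the stalks at $0$ of $e_x^*\operatorname{FM}(M)$ and $e_y^*\operatorname{FM}^D(\Sigma M)$ are isomorphic modulo every power of the maximal ideal. By Lemma 6.1, they are isomorphic over the ring of convergent power series on $H^1(A,\mathbb C)$. An isomorphism between stalks of perfect complexes extends to a neighbourhood. This proves (1).

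### Part (2)

The equality of sets follows from (1) by taking derived fibres at $0$. The de Rham loci are linear and satisfy the codimension bound by [Sch, Theorems 2.2 and 4.1]. The group isomorphism $\operatorname{NAH}$ commutes with pullback along maps $A\to B$. So it preserves linear subsets and their codimensions.

### Part (3)

Fix $t\in\mathbb C^*$. Make $\Xi$ itself a balanced functor by $b_h=g_t(h)\otimes-$, with $g_t$ as in Lemma 2.1(b). Theorem 4.1 gives an exact endofunctor $\Sigma_t$ of $\operatorname{Hol}(A)$ with $\Sigma_t\Xi\cong\Xi$. In particular, $\Sigma_t$ fixes, up to isomorphism, every simple module and every complex that comes from $D^b\mathcal T(A)$.

The proofs of Theorem A(2)–(4), Lemma 5.2, (6.2) and (7.1) used that $s$ is an isomorphism of tensor functors, and that $\Xi_0$ has the properties in (T1), (T2) and (T4). The pair $(\Xi,g_t)$ has the same properties. So these proofs apply to $\Sigma_t$, with de Rham objects on both sides and with the identity in place of the Corlette–Simpson correspondence.

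The Hodge structure $H$ above has weight $-1$. The pushout computation therefore gives $\kappa(v)=v\circ g_t^{-1}=tv$. Thus multiplication by $t$ on $H^1(A,\mathbb C)$ identifies the germ of $e_x^*\operatorname{FM}(M)$ with the germ of $e_x^*\operatorname{FM}(\Sigma_tM)$.

If $M\in D^b\operatorname{MHM}(A)$, then $\Sigma_tM\cong M$ by (T6). So each jump ideal $\mathfrak a$ of $e_x^*\operatorname{FM}(M)$ at $0$ is invariant under all scalings. Its image modulo $\mathfrak m^j$ is then a graded subspace for every $j$. By Krull's intersection theorem, $\mathfrak a$ contains the homogeneous components of its elements and is generated by them. ∎

**Remark.** The proof of (3) applies to every complex of mixed twistor modules in $D^b\mathcal T(A)$. Unlike (1) and (2), it fails for general holonomic modules. Every finite length sheaf on $A^\natural$ is, up to shift, the transform of a flat bundle, because $\operatorname{FM}$ is an equivalence (see [Sch]). Hence every finite subscheme occurs as a jump scheme. An example that is not a cone has ideal $(z_2-z_1^2,\ z_1^3,\ z_3,\dots,z_{2\dim A})$ in exponential coordinates. The corresponding flat bundle underlies no object of $\mathcal T(A)$, yet Theorem B(1) and (2) apply to it.
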